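\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the resonances of large covers of Schottky surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface whose limit set has dimension $\delta$. Random covers of $X$ are known to have no new resonances in compact subsets of $\{\re s>\delta/2\}$. We prove that no family of covers does better: every cover of degree $n$ has at least $cn$ resonances in any prescribed neighbourhood of the segment $[\delta/2,\delta]$. For covers with few short geodesics, such as congruence or random covers, we find the asymptotic number of resonances in small discs centred at $\delta/2$. The proof combines a {\it second moment} computation, governed by the pressure of twice the potential, with a {\it local functional equation} for twisted Selberg zeta functions.
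\end{abstract}

\maketitle

\section{Introduction}
Let $X=\Gamma\backslash\Hyp$ be a convex co-compact hyperbolic surface, also called a Schottky surface. This means that $X$ is orientable, geometrically finite, of infinite area and without cusps. We assume throughout that $\Gamma$ is non-elementary. The resolvent $(\Delta_X-s(1-s))^{-1}$ of the positive Laplacian continues meromorphically to $\C$, and its poles are the {\it resonances} of $X$, see \cite{Borthwick}. The rightmost resonance is the Hausdorff dimension $\delta\in(0,1)$ of the limit set of $\Gamma$. A finite cover $Y\to X$ inherits all the resonances of $X$, and its other resonances are called {\it new}. Resonance-free regions that are uniform in the cover are a basic tool in orbit counting and sieving. For congruence covers, such regions were obtained by Bourgain--Gamburd--Sarnak \cite{BGS} and Oh--Winter \cite{OW}. For random covers of large degree, Magee--Naud \cite{MN} excluded new resonances from compact subsets of $\{\re s>3\delta/4\}$, and Calder\'on--Magee--Naud \cite{CMN} improved this to $\{\re s>\delta/2\}$. The value $\delta/2$ is expected to be optimal because of a conjecture of Jakobson--Naud \cite{JN} on the high frequency resonances of a fixed surface.

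Is $\delta/2$ really a barrier? Could a well chosen family of covers go beyond it? For closed surfaces and for regular graphs the corresponding barriers, due to Huber \cite{Huber} and to Alon and Boppana \cite{Nilli}, are statements about self-adjoint operators. Here $\delta/2<1/2$, so the resonances in question are not eigenvalues and there is no min-max principle. The existence results that we know of are the following. Large discs contain a number of resonances proportional to the degree, by Pohl--Soares \cite{PS}; see also \cite{JN2}. Jakobson--Naud--Soares \cite{JNS} showed that large abelian covers have new resonances close to $\delta$. They also showed that if $\delta>3/4$, congruence covers of large prime level have new resonances with $\re s\geq\delta-3/4-\epsilon$, in a window of slowly growing height.

To state our result, let $N_Y(A)$ be the number of resonances of $Y$ in $A\subset\C$, counted with multiplicity, and let $D(s,r)$ be the open disc with centre $s$ and radius $r$. A sequence of covers $X_j\to X$ of degree $n_j$ {\it converges to $\Hyp$} (in the sense of Benjamini--Schramm) if, for every $L$, the number of closed geodesics of length at most $L$ on $X_j$ is $o(n_j)$. The {\it random cover} of degree $n$ is the one defined by a uniformly chosen homomorphism from $\Gamma$ to the symmetric group on $n$ letters.

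\begin{theorem}\label{main}
There exist $r_*>0$ and $C_X>0$, depending only on $X$, such that the following holds with
$$\Omega:=\{\re s>\delta/2\}\cup D(\delta/2-r_*,r_*).$$
\begin{enumerate}
\item For all $\epsilon>0$ there is $c>0$ such that {\bf every} cover of $X$ of degree $n$ has at least $cn$ resonances at distance less than $\epsilon$ from the segment $[\delta/2,\delta]$.
\item Assume that $X_j$ converges to $\Hyp$. Then $N_{X_j}(K)=o(n_j)$ for all compact $K\subset\Omega$. Moreover, for all $\eta>0$ there is $r_0=r_0(X,\eta)>0$ such that for each $r\in(0,r_0)$ and all $j$ large enough,
\begin{equation}\label{cubic}
\left|N_{X_j}\big(D(\delta/2,r)\big)-C_X\,r^3n_j\right|\leq\eta\,r^3n_j.
\end{equation}
\item A finite cover whose shortest closed geodesic has length $L\geq2$ has a resonance at distance $O_X(\log L/L)$ from $\delta/2$.
\item Fix a compact set $K\subset\Omega$, and $\eta,r$ as in $(2)$. With probability tending to $1$ as $n\to\infty$, the random cover of degree $n$ satisfies \eqref{cubic} and has no new resonance in $K$.
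\end{enumerate}
\end{theorem}

The first statement is an Alon--Boppana theorem for resonances: all but boundedly many of the resonances that it provides are new. In particular the gap of \cite{CMN} is optimal, unconditionally. The constant $C_X$ is given in \eqref{constant} in terms of the Patterson--Sullivan measure. Near $\delta/2$ the complement of $\Omega$ is a cusp on which $|\re s-\delta/2|=O(|\im s|^2)$. Thus the resonances counted in \eqref{cubic} concentrate along the line $\re s=\delta/2$, with a density that vanishes to second order on the real axis, as the Plancherel density does for closed surfaces. In $(4)$, the absence of new resonances in the half-plane is the theorem of \cite{CMN}. The resonance-free disc to the {\it left} of $\delta/2$ appears to be new. Our theorem concerns large degree and bounded frequency; it does not settle the conjecture of \cite{JN} for a fixed surface.

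Our second moment computation resembles an argument used by Naud \cite{Naud} for circle extensions of Anosov maps. He averages the square of a twisted orbit sum over the twist, and retains only the terms in which an orbit is paired with itself. This diagonal sum grows at a rate given by the pressure of twice the potential, and its growth forces the twisted operators to have spectrum. In our setting the twist is the permutation representation of the cover, the average is over the sheets, and the pressure of the doubled potential vanishes at $s=\delta/2$. Naud concludes by comparing with a bound on the number of eigenvalues. For a cover this number is of order $n$, and the comparison would require control of orbits much longer than $\log n$. We regard the diagonal sum instead as the trace of an operator, whose leading eigenvalue crosses $1$ at $\delta/2$. Together with time reversal symmetry, this crossing produces a functional equation near $\delta/2$, valid for all twists at once. We then use the principle that a one-sided bound on a normalized log-determinant can force zeros. We take this principle from McKenzie \cite{McKenzie}, whose Alon--Boppana bound for non-backtracking matrices of graphs converging to a Galton--Watson tree is the closest analogue of $(1)$ that we know.

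\bigskip
\noindent{\bf An example: congruence covers.} Let $\Gamma\subset\mathrm{SL}_2(\Z)$ be a Schottky group and let $\Gamma(q)$ be the kernel of its reduction modulo $q$. A nontrivial element of $\Gamma(q)$ has trace of modulus at least $q-2$, so the closed geodesics of $X(q)=\Gamma(q)\backslash\Hyp$ have length at least $2\log q-O(1)$. Whatever the value of $\delta$, Theorem \ref{main} gives a resonance of $X(q)$ at
$$s=\frac{\delta}{2}+O\left(\frac{\log\log q}{\log q}\right),$$
and about $C_Xr^3[\Gamma:\Gamma(q)]$ resonances in $D(\delta/2,r)$ for $r$ small and $q$ large. The abscissa $\delta/2$ exceeds the abscissa $\delta-3/4$ of \cite{JNS} by more than $1/4$. No analogue of Selberg's eigenvalue conjecture for $\Gamma$ can hold in a half-plane larger than $\{\re s>\delta/2\}$.

\bigskip
Here is the plan. In \S2 we state the properties of transfer operators that we need, and reduce Theorem \ref{main} to a proposition on twisted zeta functions. In \S3 we average over the sheets, prove the functional equation and count zeros near $\delta/2$. In \S4, two more second moment arguments deal with covers that have many short geodesics and with random covers. The construction of the transfer operators is postponed to \S5.

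\section{Transfer operators and reduction to a spectral problem}
We recall some standard facts, for which we refer to \cite[Chapters 14 and 15]{Borthwick}. There are $p\geq2$ and open discs $D_b$, $b\in\cA=\{1,\dots,2p\}$, centred on $\R$ and with disjoint closures, with the following property. Writing $\bar b=b+p$ mod $2p$, there are $\gamma_b\in\Gamma$ with $\gamma_{\bar b}=\gamma_b^{-1}$ such that $\gamma_b$ maps the exterior of $\overline{D_{\bar b}}$ onto $D_b$, and $\Gamma$ is freely generated by $\gamma_1,\dots,\gamma_p$. We denote by $|\gamma|$ the word length and by $\ell(\gamma)$ the translation length. Let $\cC_k$ be the set of cyclically reduced words of length $k$. On $\cC_k$, the length $\ell(\gamma)$ is comparable to $k$. For $\sigma\in\R$ there is $\theta<1$ such that
\begin{equation}\label{pressure}
\sum_{\gamma\in\cC_k}e^{-\sigma\ell(\gamma)}=e^{kP(\sigma)}\big(1+O(\theta^k)\big),
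\end{equation}
see \cite[Chapter 5]{PP}. Here $P(\sigma)$ is the topological pressure of $-\sigma$ times the logarithm of the derivative of the Bowen--Series map. It is real analytic, with $P'<0$ and $P(\delta)=0$.

Let $\Lambda\subset\R$ be the limit set and $\Lambda_b=\Lambda\cap D_b$. The Patterson--Sullivan measure $\mu$ is a finite measure with support $\Lambda$ such that $\mu(\gamma A)=\int_A|\gamma'|^\delta d\mu$ for all $\gamma\in\Gamma$ and all Borel sets $A\subset\Lambda$. We set
$$I_2:=\sum_{a\neq b}\int_{\Lambda_a\times\Lambda_b}\frac{d\mu(\xi)d\mu(\eta)}{|\xi-\eta|^{2\delta}},\qquad
I_3:=\sum_{a,b,c\ \mathrm{distinct}}\int_{\Lambda_a\times\Lambda_b\times\Lambda_c}\frac{d\mu(\xi)d\mu(\eta)d\mu(\zeta)}{|\xi-\eta|^{\delta}|\eta-\zeta|^\delta|\zeta-\xi|^\delta}.$$
Both numbers are finite and positive. The constant of Theorem \ref{main} is
\begin{equation}\label{constant}
C_X:=\frac{4\,|P'(\delta)|^3\,I_2^3}{3\pi\,I_3^2}.
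\end{equation}

Let $\rho$ be a unitary representation of $\Gamma$ on a space $V$ of dimension $n$, with normalized character $\chi=n^{-1}\Tr\rho$. The twisted Selberg zeta function is defined for $\re s>\delta$ by
\begin{equation}\label{zeta}
Z(s,\rho):=\exp\big(-nF_\chi(s)\big),\qquad F_\chi(s):=\sum_{[\gamma]\neq[e]}\frac{\chi(\gamma)}{m(\gamma)}\,\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}}.
\end{equation}
The sum is over conjugacy classes, and $\gamma$ is the $m(\gamma)$-th power of a primitive element. If $\rho$ is the permutation representation of a cover $Y$, then $Z(s,\rho)$ is the Selberg zeta function of $Y$ (see \cite{JNS}). It is entire, and its zeros in $\{\re s>0\}$ are the resonances of $Y$, with multiplicities \cite{PatPer}.

A {\it block matrix} will be an operator $S=(S_{bc})_{b,c\in\cA}$ on $\cH^{\cA}$, where $\cH=\ell^2(\Z_{\geq0})$. We call it {\it admissible} if it is trace class and $S_{bb}=0$ for all $b$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, $S^T$ for the transpose, and $\diag S$ for the block diagonal part. Block matrices act on $(\cH\otimes V)^{\cA}$, trivially on the factor $V$. On this space we define a unitary involution by
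$$(J_\rho f)_b:=\rho(\gamma_b)f_{\bar b}.$$
Let $\cB$ be the Hilbert space of block diagonal Hilbert--Schmidt matrices $R=(R_b)$. We set $R^\sharp:=(R_{\bar b})$, so that
\begin{equation}\label{flip}
J_\rho RJ_\rho=R^\sharp.
\end{equation}
Finally, the {\it diagonal operator} of an admissible matrix $S$ is
$$\cM_S:\cB\to\cB,\qquad \cM_S(R):=\diag(SR^\sharp S^*).$$

\begin{theorem}\label{box}
There is a family $S(s)$, $\re s>0$, of admissible matrices, holomorphic in trace norm, with the following properties.
\begin{enumerate}
\item $S(s)^T=S(s)$, and $S(s)$ has real entries when $s$ is real.
\item For all $\rho$, the function $\det(1-S(s)J_\rho)$ is the holomorphic continuation of $Z(s,\rho)$.
\item The operator $\cM_{S(s)}$ is trace class on $\cB$. With $\sigma=\re s$,
$$\Tr_{\cB}\big(\cM_{S(s)}^k\big)=\sum_{\gamma\in\cC_k}\frac{e^{-2\sigma\ell(\gamma)}}{(1-e^{-\ell(\gamma)})^2}.$$
The number $e^{P(2\sigma)}$ is an algebraically simple eigenvalue, and all other eigenvalues have smaller modulus.
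\item Let $S_0=S(\delta/2)$. There is a real symmetric $E\in\cB$ such that
$$\cM_{S_0}(E)=E,\qquad\Tr(EE^\sharp)=I_2,\qquad\Tr\big((S_0E^\sharp)^3\big)=I_3.$$
\end{enumerate}
\end{theorem}

The operator $S(s)J_\rho$ is the usual transfer operator of \cite{GLZ,JNS}, written in a basis in which time reversal becomes transposition. The sum in $(3)$ is the counterpart of the diagonal sum of \cite{Naud}. We prove Theorem \ref{box} in \S5 and take it for granted until then.

A sequence of finite dimensional unitary representations is {\it asymptotically regular} if its normalized characters tend to $0$ at every $\gamma\neq e$. Our main result follows from the next statement.

\begin{prop}\label{mainprop}
There is $r_*>0$ such that, with $\Omega$ as in Theorem \ref{main}, the following holds.
\begin{enumerate}
\item Let $\rho_j$ be asymptotically regular, of dimension $n_j$. Then the conclusions of Theorem \ref{main}\,$(2)$ hold for the zeros of $Z(s,\rho_j)$.
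\item If $L$ is large enough and $\chi(\gamma)=0$ whenever $0<\ell(\gamma)<L$, then $Z(s,\rho)$ has a zero at distance $O_X(\log L/L)$ from $\delta/2$.
\item Let $\chi$ be a pointwise limit of normalized permutation characters. If $\chi(\omega)>0$ for some $\omega\neq e$, then the series $F_\chi(\sigma)$ diverges for $0<\sigma<\delta/2$.
\item Let $\rho_n^0$ be the permutation representation of the random cover of degree $n$, restricted to vectors of sum zero. For compact $K\subset\Omega$, with probability tending to $1$, $Z(s,\rho_n^0)$ has no zero in $K$.
\end{enumerate}
\end{prop}

We will study zeros through the subharmonic functions
$$u_\rho(s):=\frac1n\log|Z(s,\rho)|\leq\|S(s)\|_1,\qquad\re s>0.$$
The Riesz measure $\frac1{2\pi}\nabla^2u_\rho$ is $1/n$ times the counting measure of the zeros. We use the following compactness theorem \cite[Theorem 4.1.9]{Hormander}. If a sequence of subharmonic functions on a connected open set is locally uniformly bounded above, and does not tend to $-\infty$ locally uniformly, then a subsequence converges in $L^1_{\mathrm{loc}}$ and almost everywhere to a subharmonic function. The Riesz measures then converge vaguely. This applies to every sequence $u_{\rho_j}$, because $|u_\rho(\delta+1)|\leq F_1(\delta+1)$.

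Let us deduce Theorem \ref{main}. For a cover, $\chi(\gamma)$ is the proportion of sheets fixed by $\gamma$. The number of closed geodesics of the cover that have length $\ell(\gamma)$ and project to the geodesic of $\gamma$ is between $n\chi(\gamma)/m(\gamma)$ and $n\chi(\gamma)$. Hence $X_j$ converges to $\Hyp$ exactly when the permutation representations are asymptotically regular. Statements $(2)$ and $(3)$ therefore follow from parts $(1)$ and $(2)$ of the proposition. (For bounded $L$, use the resonance $\delta$.)

For the random cover, the expected number of sheets fixed by a given $\gamma\neq e$ is bounded \cite{Nica}. So every subsequence of degrees has a further subsequence along which the covers almost surely converge to $\Hyp$, and \eqref{cubic} holds with probability tending to $1$. The new resonances in $\Omega$ are the zeros of $Z(s,\rho_n^0)$, so statement $(4)$ follows from part $(4)$.

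Suppose finally that statement $(1)$ fails for some $\epsilon\in(0,\delta/2)$, and let $U$ be the open $\epsilon$-neighbourhood of $[\delta/2,\delta]$. There are then covers $X_j$ with $N_{X_j}(U)=o(n_j)$. Passing to a subsequence, we can assume that the normalized characters converge pointwise to some $\chi\geq0$, and that $u_{\rho_j}\to u$ in $L^1_{\mathrm{loc}}$. The function $u$ is harmonic on the simply connected set $U\cup\{\re s>\delta\}$, and $u=-\re F_\chi$ for $\re s>\delta$ by dominated convergence. Thus $F_\chi$ continues holomorphically to $U$. By Landau's theorem \cite[Theorem 10]{HR}, a Dirichlet series with nonnegative coefficients is singular at its abscissa of convergence, if this is finite. It follows that the series $F_\chi(\sigma)$ converges for $\sigma>\delta/2-\epsilon$. By part $(3)$, $\chi$ vanishes off the identity, so $X_j$ converges to $\Hyp$. Now \eqref{cubic}, with $\eta=C_X/2$ and a small $r<\epsilon$, contradicts $N_{X_j}(U)=o(n_j)$. $\square$

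\section{Existence of zeros near $\delta/2$ via averaging over the sheets}
In this section we prove parts $(1)$ and $(2)$ of Proposition \ref{mainprop}. We always write
$$h=s-\delta/2.$$

\subsection{An upper bound on the determinant}
Let $S$ be admissible. Expanding the product gives
\begin{equation}\label{expand}
(SJ_\rho)^k=\sum_{|\gamma|=k}A_\gamma\otimes\rho(\gamma).
\end{equation}
For a reduced word $\gamma=\gamma_{c_1}\cdots\gamma_{c_k}$, the block matrix $A_\gamma$ has at most one nonzero column, with entries
\begin{equation}\label{Agamma}
(A_\gamma)_{b\bar c_k}=S_{bc_1}S_{\bar c_1c_2}\cdots S_{\bar c_{k-1}c_k}.
\end{equation}
Words that are not reduced do not contribute, since $S_{bb}=0$.

\begin{lemma}\label{upper}
For all admissible $S$ and $k\geq2$ we have
\begin{equation}\label{diagsum}
\sum_{|\gamma|=k}\|A_\gamma\|_2^2\leq\|S\|_2^4\,\|\cM_S^{k-2}\|.
\end{equation}
Moreover, there is $C(S,k)$ such that for all $\rho$,
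$$\frac1n\log|\det(1-SJ_\rho)|\leq2k\|S\|_2^4\,\|\cM_S^{k-2}\|+C(S,k)\max_{1\leq|\gamma|\leq2k}|\chi(\gamma)|.$$
\end{lemma}
\noindent{\it Proof}. Put $R_1=\diag(SS^*)$, so that $\|R_1\|_2\leq\|S\|_2^2$. By \eqref{Agamma}, the left side of \eqref{diagsum} is the trace of the matrix $\cM_S^{k-1}(R_1)$. Since $|\Tr(\cM_S(R))|\leq\|S\|_2^2\|R\|_2$ for all $R\in\cB$, we get \eqref{diagsum}.

For every $\lambda\in\C$,
$$\log|1-\lambda|+\re\sum_{i=1}^{2k-1}\frac{\lambda^i}{i}\leq2k|\lambda|^{2k}.$$
For $|\lambda|\leq1$ this follows from the usual bound on Weierstrass factors. For $|\lambda|\geq1$ each of the $2k$ terms is at most $|\lambda|^{2k}$. We sum over the eigenvalues of $SJ_\rho$, and apply Lidskii's theorem and Weyl's inequality \cite{Simon}, to obtain
$$\log|\det(1-SJ_\rho)|\leq\sum_{i=1}^{2k-1}\big|\Tr\big((SJ_\rho)^i\big)\big|+2k\|(SJ_\rho)^k\|_2^2.$$
By \eqref{expand},
$$\frac1n\Tr\big((SJ_\rho)^i\big)=\sum_{|\gamma|=i}\chi(\gamma)\Tr A_\gamma,\qquad
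\frac1n\|(SJ_\rho)^k\|_2^2=\sum_{|\gamma|=|\omega|=k}\chi(\gamma\omega^{-1})\Tr(A_\gamma A_{\omega}^*).$$
The diagonal terms $\gamma=\omega$ are bounded by \eqref{diagsum}. Each remaining term contains the value of $\chi$ at a nontrivial word of length at most $2k$. $\square$

\medskip
Letting first $j\to\infty$ and then $k\to\infty$, we deduce that if $\cM_S$ has spectral radius less than $1$ and $\rho_j$ is asymptotically regular, then
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\frac1{n_j}\log|\det(1-SJ_{\rho_j})|\leq0.
\end{equation}
This applies to $S(s)$ when $\re s>\delta/2$. We now construct a second admissible family, to which it applies on the other side of $\delta/2$.

\subsection{A functional equation near $\delta/2$}
Set
$$\beta:=-2P'(\delta)>0,\qquad\kappa:=\frac{\beta^3I_2^3}{6I_3^2}=\pi C_X.$$

\begin{prop}\label{FE}
On a neighbourhood of $\delta/2$ there are a holomorphic function $\Phi$ and a family $\widetilde S(s)$ of admissible matrices, holomorphic in trace norm, such that for every unitary representation $\rho$ of finite dimension $n$,
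\begin{equation}\label{functional}
Z(s,\rho)=e^{n\Phi(s)}\det\big(1-\widetilde S(s)J_\rho\big).
\end{equation}
We have $\widetilde S(\delta/2)=S_0$ and $\Phi(s)=\kappa h^3+O(|h|^4)$. The spectral radius of $\cM_{\widetilde S(s)}$ is
\begin{equation}\label{reversed}
1+\beta\re h+O(|h|^2).
\end{equation}
\end{prop}

The spectral radius of $\cM_{S(s)}$ is $1-\beta\re h+O(|h|^2)$, so to first order \eqref{functional} exchanges $s$ and $\delta-s$. The factorization below is of Ihara--Bass type. Related factorizations, based on the recursion for Green functions on a tree, appear in \cite{Anantharaman,BC}. The solution $R(s)$ is found by the method of Crandall--Rabinowitz \cite{CR}.

\medskip
\noindent{\it Proof}. {\it Step 1: factorization.} Write $S=S(s)$. For small $R\in\cB$, set
$$\widetilde S:=(1-SR^\sharp)^{-1}(S-R).$$
By \eqref{flip},
\begin{equation}\label{factor}
(1-SJ_\rho)(1+RJ_\rho)=(1-SR^\sharp)-(S-R)J_\rho=(1-SR^\sharp)(1-\widetilde SJ_\rho).
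\end{equation}
Suppose that $R$ solves
\begin{equation}\label{riccati}
\diag\widetilde S=0.
\end{equation}
Since $\widetilde S=S-R+SR^\sharp\widetilde S$, we have $R=\diag(SR^\sharp\widetilde S)$. So $R$ is trace class and $\widetilde S$ is admissible. The same formula shows that if $R$ depends holomorphically on $s$ in $\cB$, then $R$ and $\widetilde S$ are holomorphic in trace norm. Odd powers of $RJ_\rho$ have zero diagonal blocks, and $(RJ_\rho)^2=RR^\sharp$. Hence
$$\det(1+RJ_\rho)=\exp\Big(\frac n2\Tr\log(1-RR^\sharp)\Big),$$
where the trace is taken on $\cH^\cA$. Taking determinants in \eqref{factor} gives \eqref{functional}, with
\begin{equation}\label{Phi}
\Phi=\Tr\log(1-SR^\sharp)-\frac12\Tr\log(1-RR^\sharp).
\end{equation}
Equation \eqref{riccati} does not involve $\rho$. It always has the solution $R=0$, and we need another one.

{\it Step 2: a second solution.} Consider on $\cB$ the symmetric bilinear form $\langle R,R'\rangle=\Tr(R^\sharp R')$, and set
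$$\cN_s(R):=\diag(SR^\sharp S),\qquad Q_s(R):=\diag(SR^\sharp SR^\sharp S).$$
Because $\diag S=0$ and $\diag(SR^\sharp R)=0$, we have
\begin{equation}\label{taylor}
\diag\widetilde S=\cN_s(R)-R+Q_s(R)+O(\|R\|_2^3).
\end{equation}
The operator $\cN_s$ is holomorphic in $s$, and symmetric for $\langle\cdot,\cdot\rangle$ by cyclicity of the trace. For real $s$ it equals $\cM_{S(s)}$, by Theorem \ref{box}\,(1). This is where time reversal is used. Write $\cM=\cM_{S_0}=\cN_{\delta/2}$. Its eigenvalue $1$ is simple, with eigenvector $E$ and left eigenvector $\langle\cdot,E\rangle$. Therefore $\cM-1$ is an isomorphism of the hyperplane $\cB_0=\{B\in\cB:\langle B,E\rangle=0\}$ onto itself. By Theorem \ref{box}\,(4),
$$\langle E,E\rangle=I_2,\qquad\langle Q_{\delta/2}(E),E\rangle=I_3.$$
Denote by a dot the derivative at $s=\delta/2$. First order perturbation theory for the simple eigenvalue $e^{P(2s)}$, $s$ real, gives
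\begin{equation}\label{slope}
\langle\dot\cN(E),E\rangle=2\Tr(\dot SE^\sharp S_0E^\sharp)=-\beta I_2.
\end{equation}

We look for $R=t(E+B)$, with $t\in\C$ and $B\in\cB_0$. The map
$$G(h,t,B):=t^{-1}\diag\widetilde S=(\cN_s-1)(E+B)+tQ_s(E+B)+O(|t|^2)$$
is holomorphic near the origin, where it vanishes. Its differential there in the variables $(t,B)$ is
$$(t,B)\mapsto tQ_{\delta/2}(E)+(\cM-1)B.$$
This is an isomorphism from $\C\times\cB_0$ onto $\cB$, since $I_3\neq0$. The implicit function theorem gives holomorphic $t(h)$ and $B(h)$, vanishing at $0$, with $G(h,t(h),B(h))=0$. Differentiating at $0$ and pairing with $E$, we find $-\beta I_2+t'(0)I_3=0$. We have thus obtained a holomorphic solution of \eqref{riccati} of the form
$$R(s)=\tau hE+O(|h|^2),\qquad\tau:=\beta I_2/I_3.$$

{\it Step 3: expansion of $\Phi$.} Since $\Tr(SR^\sharp)=0$, formula \eqref{Phi} gives
$$\Phi=\frac12\langle R-\cN_s(R),R\rangle-\frac13\langle Q_s(R),R\rangle+O(\|R\|_2^4).$$
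By \eqref{riccati} and \eqref{taylor}, $R-\cN_s(R)=Q_s(R)+O(\|R\|_2^3)$. Hence
$$\Phi(s)=\frac16\langle Q_s(R),R\rangle+O(|h|^4)=\frac{\tau^3I_3}{6}h^3+O(|h|^4)=\kappa h^3+O(|h|^4).$$

{\it Step 4: the spectral radius.} We have $\widetilde S(s)=S_0+hS_1+O(|h|^2)$, where
$$S_1=\dot S+\tau(S_0E^\sharp S_0-E)$$
is real and symmetric. Consequently,
$$\cM_{\widetilde S(s)}(B)=\cM(B)+\diag\big(hS_1B^\sharp S_0+\bar hS_0B^\sharp S_1\big)+O(|h|^2\|B\|_2).$$
By Theorem \ref{box}\,(3), for small $h$ the spectral radius is the modulus of the simple eigenvalue close to $1$. That eigenvalue equals
$$1+\frac{2\re h}{I_2}\Tr(S_1E^\sharp S_0E^\sharp)+O(|h|^2).$$
Now $\Tr(EE^\sharp S_0E^\sharp)=0$, because $\diag S_0=0$. Using \eqref{slope} we get
$$2\Tr(S_1E^\sharp S_0E^\sharp)=-\beta I_2+2\tau I_3=\beta I_2,$$
which proves \eqref{reversed}. $\square$

\medskip
We can now choose $r_*$. The disc $\cD:=D(\delta/2-r_*,r_*)$ is the set where $\re h<-|h|^2/(2r_*)$. We take $r_*$ so small that Proposition \ref{FE} applies on a neighbourhood of $\overline\cD$ and that, by \eqref{reversed}, $\cM_{\widetilde S(s)}$ has spectral radius less than $1$ for all $s\in\cD$.

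\subsection{Counting the zeros}
We prove part $(1)$ of Proposition \ref{mainprop}. Let $\cU$ be the set of subharmonic functions on $\{\re s>0\}$ that are $L^1_{\mathrm{loc}}$ limits of $u_{\rho_j}$ for some asymptotically regular sequence. Let $u\in\cU$, with Riesz measure $\nu_u$. The constants $C$ below do not depend on $u$.

By \eqref{limsup} and \eqref{functional}, we have $u\leq0$ on $\{\re s>\delta/2\}$ and $u\leq\re\Phi$ on $\cD$. These inequalities hold almost everywhere at first, and then everywhere by the sub-mean value property. By \eqref{zeta} and dominated convergence, $u=0$ for $\re s>\delta$. The maximum principle gives
\begin{equation}\label{right}
u=0\quad\text{on }\{\re s>\delta/2\}.
\end{equation}
In particular $u(\delta/2)\geq0$, by upper semicontinuity.

Let $M(r):=\sup_{|h|\leq r}u\geq0$. For small $r$ we have $u\leq Cr^3$ on $\Omega\cap D(\delta/2,2r)$, while $D(\delta/2,2r)\setminus\Omega$ has area $O(r^3)$. The sub-mean value inequality on discs of radius $r$ yields
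$$M(r)\leq Cr^3+CrM(2r).$$
Since $u(s)\leq\|S(s)\|_1$, the function $M$ is bounded near $0$, uniformly in $u$. Applying the inequality three times, we obtain for small $r$
\begin{equation}\label{growth}
M(r)\leq Cr^3.
\end{equation}

We claim that
\begin{equation}\label{left}
u=\re\Phi\quad\text{on }\cD.
\end{equation}
Otherwise the subharmonic function $v=u-\re\Phi\leq0$ is negative throughout $\cD$, by the maximum principle. Its maximum on the concentric circle of radius $r_*/2$ is then negative. Comparing $v$ with a multiple of the logarithm on the annulus between this circle and $\partial\cD$, we find $c>0$ such that $v(s)\leq-c\operatorname{dist}(s,\partial\cD)$ on the annulus. For small $r$, the arc $\{|h|=r,\ |\arg(-h)|\leq\pi/4\}$ lies in the annulus, at distance at least $r/2$ from $\partial\cD$. Together with \eqref{growth}, this shows that the mean of $u$ on the circle $|h|=r$ is at most $-cr/8+Cr^3$. This is negative for small $r$, contradicting $u(\delta/2)\geq0$. So \eqref{left} holds.

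By \eqref{right} and \eqref{left}, $\nu_u(\Omega)=0$ for all $u\in\cU$. By compactness, $Z(s,\rho_j)$ has $o(n_j)$ zeros in each compact subset of $\Omega$.

Next take any $u_i\in\cU$ and any $r_i\to0$, and consider the functions $h\mapsto r_i^{-3}u_i(\delta/2+r_ih)$. They are subharmonic, and locally uniformly bounded above by \eqref{growth}. By \eqref{right} and \eqref{left}, they converge pointwise off the imaginary axis to
$$w(x+iy)=\begin{cases}\kappa(x^3-3xy^2),&x\leq0,\\0,&x\geq0.\end{cases}$$
By the compactness theorem the convergence holds in $L^1_{\mathrm{loc}}(\C)$, so the Riesz measures converge. The function $w$ is continuous and harmonic off the imaginary axis, across which $\partial_xw$ jumps by $3\kappa y^2$. Its Riesz measure is therefore $\frac{3\kappa}{2\pi}y^2dy$ on that axis. This measure gives mass $\kappa/\pi=C_X$ to the unit disc and no mass to the unit circle. As $u_i$ and $r_i$ were arbitrary,
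$$\lim_{r\to0}\ \sup_{u\in\cU}\left|r^{-3}\nu_u\big(D(\delta/2,r)\big)-C_X\right|=0,$$
and the same holds for closed discs. Choose $r_0$ such that both suprema are less than $\eta/2$ for $r<r_0$. If \eqref{cubic} failed for infinitely many $j$, we could extract from these a subsequence with $u_{\rho_j}\to u\in\cU$. Along it, every limit point of the normalized number of zeros in $D(\delta/2,r)$ lies between the $\nu_u$-masses of the open and the closed disc. This is a contradiction. $\square$

\subsection{An effective bound}
We prove part $(2)$. Here $c,C>0$ depend only on $X$. Let $r=A\log L/L$, where $A$ is a large constant, and suppose that $Z(s,\rho)$ has no zero in $D(\delta/2,r)$. Then $u=u_\rho$ is harmonic on this disc.

Since $\ell(\gamma)\leq C|\gamma|$, the character vanishes on nontrivial words of length at most $2k$, with $k=\lfloor cL\rfloor$. So the last term in Lemma \ref{upper} is zero. The operators $\cM_{S(s)}$, and $\cM_{\widetilde S(s)}$ for $s$ near $\delta/2$, have a simple dominant eigenvalue. Hence the norms of their powers are bounded by a constant times the powers of their spectral radius, locally uniformly in $s$. Let $D'$ be the disc with centre $\delta+1$ whose leftmost boundary point is $\delta/2+r/4$. Lemma \ref{upper} and Proposition \ref{FE} give, with $\varepsilon=CLe^{-crL}=CL^{1-cA}$ and $L$ large,
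\begin{equation}\label{effective}
u\leq\varepsilon\ \text{ on }D',\qquad u(\delta/2-r/2)\leq-\kappa r^3/16+\varepsilon.
\end{equation}
By \eqref{zeta}, $|u(\delta+1)|\leq e^{-L/2}F_1(\delta+1/2)\leq\varepsilon$. The mean of $u$ over $D'$ is thus at least $-\varepsilon$, and so $\int_{D'}|u|\leq C\varepsilon$. The disc $D(\delta/2+r/2,r/4)$ lies in $D'$, and $u$ is harmonic on it. Therefore
$$|u|\leq C\varepsilon r^{-2}\quad\text{on }D(\delta/2+r/2,r/8).$$
For $A$ and $L$ large we have $\varepsilon r^{-2}\leq1$. Since $u\leq C$ on $D(\delta/2,r)$, Harnack's inequality gives $|u|\leq C$ on $D(\delta/2,3r/4)$. We now apply the three circles inequality for harmonic functions along a chain of discs. By scale invariance, there is an absolute constant $\alpha>0$ such that
$$|u(\delta/2-r/2)|\leq C(\varepsilon r^{-2})^\alpha.$$
Comparing with \eqref{effective}, we get $r^3\leq C\varepsilon+C(\varepsilon r^{-2})^\alpha$. If $A$ is large enough, the right side is $O(L^{-4})$, which is a contradiction for large $L$. $\square$

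\section{Arbitrary and random covers via second moments}
We now prove parts $(3)$ and $(4)$ of Proposition \ref{mainprop}.

\subsection{Covers with many short geodesics}
All the terms of $F_\chi(\sigma)$ are nonnegative, so as in \cite{Naud} we may discard most of them. We keep the geodesics that run along a long path and come back along the same path. A second moment over the sheets shows that many of these lift to closed geodesics. Bounds of the form $\delta/2$ are familiar for critical exponents of normal and invariant random subgroups, see \cite{FS,GL}. The argument below is a version for conjugacy classes.

Let $\chi=\lim\chi_j$ and $\theta=\chi(\omega)>0$. Since $\chi$ is a class function, we can assume that $\omega$ is cyclically reduced. Fix an integer $q$ with $q\theta\geq2$. As $2p\geq4$, there is $b\in\cA$ such that the word $\gamma_b\omega\gamma_b^{-1}$ is reduced. Fix $o\in\Hyp$, and let $\cY_T$ be the set of reduced words $y$ that begin with $\gamma_1$, end with $\gamma_b$, and satisfy $d(o,yo)\leq T$. These words have length $O(T)$. Any reduced word can be given the required first and last letters by adding a bounded number of letters. Since $\delta$ is the critical exponent of $\Gamma$, it follows that
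\begin{equation}\label{count}
\limsup_{T\to\infty}\frac1T\log\#\cY_T=\delta.
\end{equation}

For $1\leq i\leq q$ and $y\in\cY_T$, set $\omega_{i,y}=\gamma_2^i\,y\omega y^{-1}\gamma_2^{-i}$. Given $y_1,\dots,y_q\in\cY_T$ and a sheet $x$ of the $j$-th cover, let $f(x)$ be the number of indices $i$ such that $\omega_{i,y_i}$ fixes $x$. The mean of $f$ is $q\chi_j(\omega)$. A sheet fixed by two elements is fixed by their product, so the Cauchy--Schwarz inequality gives
$$\big(q\chi_j(\omega)\big)^2\leq\frac1{n_j}\sum_xf(x)^2\leq q\chi_j(\omega)+\sum_{i\neq i'}\chi_j(\omega_{i,y_i}\omega_{i',y_{i'}}).$$
We let $j\to\infty$ and average over $y_1,\dots,y_q$. Since $q\theta(q\theta-1)\geq2$,
\begin{equation}\label{pairs}
\sum_{i\neq i'}\ \sum_{y,z\in\cY_T}\chi(\omega_{i,y}\omega_{i',z})\geq2(\#\cY_T)^2.
\end{equation}
With $l=i'-i\neq0$, the element $\omega_{i,y}\omega_{i',z}$ is conjugate to
$$\gamma=(y\omega y^{-1})\,\gamma_2^{l}\,(z\omega z^{-1})\,\gamma_2^{-l}.$$
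This word is cyclically reduced as written. It satisfies $m(\gamma)\leq|\gamma|=O(T)$ and $\ell(\gamma)\leq d(o,\gamma o)\leq4T+O(1)$. Its conjugacy class determines it up to a cyclic rotation, and the word together with $i$, $i'$ and $|y|$ determines $y$ and $z$. So each conjugacy class occurs $O(T^2)$ times in \eqref{pairs}. For $\sigma>0$ we conclude that
$$F_\chi(\sigma)\geq c\,T^{-3}(\#\cY_T)^2e^{-4\sigma T},$$
with $c>0$ independent of $T\geq1$. By \eqref{count}, the right side is unbounded if $\sigma<\delta/2$. This proves part $(3)$. $\square$

\subsection{Random covers}
Let $\lambda_\Gamma$ be the regular representation of $\Gamma$. We use two known results.
\begin{itemize}
\item (Bordenave--Collins \cite{BC}.) For every finitely supported family of square matrices $(A_\gamma)$ of a fixed size, $\|\sum A_\gamma\otimes\rho_n^0(\gamma)\|$ converges in probability to $\|\sum A_\gamma\otimes\lambda_\Gamma(\gamma)\|$.
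\item (Haagerup \cite{Haagerup}.) For scalars $a_\gamma$, we have $\|\sum_{|\gamma|=k}a_\gamma\lambda_\Gamma(\gamma)\|^2\leq(k+1)^2\sum_{|\gamma|=k}|a_\gamma|^2$.
\end{itemize}
The use of strong convergence to exclude resonances follows \cite{CMN}. What is new here is that it can be applied to $\widetilde S$.

The first result extends to compact operators $A_\gamma$ by norm approximation. The squared norm of a matrix of operators is at most the sum of the squared norms of its entries. So the second result, with \eqref{expand} and \eqref{diagsum}, gives for every admissible $S$
$$\|(SJ_{\lambda_\Gamma})^k\|^2\leq(k+1)^2\sum_{|\gamma|=k}\|A_\gamma\|_2^2\leq(k+1)^2\|S\|_2^4\,\|\cM_S^{k-2}\|.$$
Let $\widehat S(s)$ stand for $S(s)$ if $\re s>\delta/2$, and for $\widetilde S(s)$ if $s\in\cD$. For $s_0\in\Omega$, the operator $\cM_{\widehat S(s_0)}$ has spectral radius less than $1$. Hence $\|(\widehat S(s_0)J_{\lambda_\Gamma})^k\|<1/2$ for some $k$. With probability tending to $1$, the same inequality holds with $\rho_n^0$ in place of $\lambda_\Gamma$. Because $J_{\rho_n^0}$ is unitary, we then have $\|(\widehat S(s)J_{\rho_n^0})^k\|<1$ on a neighbourhood of $s_0$ that does not depend on the cover. On this neighbourhood $1-\widehat S(s)J_{\rho_n^0}$ is invertible, so $Z(s,\rho_n^0)\neq0$ by Theorem \ref{box}\,(2) or by \eqref{functional}. Finitely many such neighbourhoods cover $K$, and part $(4)$ follows. $\square$

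\section{The matrices $S(s)$ and the spectrum of the diagonal operator}
It remains to prove Theorem \ref{box}.

\subsection{Weighted composition operators}
Let $\D$ be the open unit disc and $\iota(z)=1/z$. For $\re s>0$ write
$$K_w(z):=(1-zw)^{-2s}=\sum_{k\geq0}e_k(z)e_k(w),\qquad e_k(z):=\left(\frac{2s(2s+1)\cdots(2s+k-1)}{k!}\right)^{1/2}z^k.$$
The square roots are holomorphic in $s$ and positive for real $s$. They and their inverses grow at most polynomially in $k$, locally uniformly in $s$. We identify a function $f$ holomorphic near $\overline\D$ with its sequence of coefficients in the family $(e_k)$, which is an exponentially decaying vector of $\cH$. For $w\in(-1,1)$ we then have $f^TK_w=f(w)$.

Let $\mathcal G$ be the set of M\"obius maps $g$ with real coefficients such that $g(\overline\D)\subset\D$. We write $g(z)=(Az+B)/(Cz+D)$, with $AD-BC=\pm1$ and $D>|C|$. Let $W_g$ be the matrix, in the family $(e_k)$, of the operator
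$$f\mapsto(Cz+D)^{-2s}f\circ g.$$
On $[-1,1]$ the weight equals $|g'|^s$. The formula for the transpose below is a form of Cowen's adjoint formula \cite{Cowen}.

\begin{lemma}\label{comp}
For $g\in\mathcal G$, the matrix $W_g$ is trace class, holomorphic in $s$, and real for real $s$. For $g,\tilde g\in\mathcal G$ and $w\in(-1,1)$ we have
$$W_gW_{\tilde g}=W_{\tilde g\circ g},\qquad W_g^T=W_{\iota g^{-1}\iota},\qquad W_g^TK_w=|g'(w)|^sK_{g(w)}.$$
If $z_0$ is the fixed point of $g$ in $\D$, then $\Tr W_g=|g'(z_0)|^s/(1-g'(z_0))$.
\end{lemma}
\noindent{\it Proof}. Applying the operator to $K_w$ gives
$$\sum_{k,l}(W_g)_{kl}\,e_k(z)e_l(w)=(D+Cz-Bw-Azw)^{-2s}.$$
The right side is holomorphic near $\overline\D\times\overline\D$. By Cauchy's estimates, the entries $(W_g)_{kl}$ decay exponentially in $k+l$, locally uniformly in $s$. This gives the first sentence of the lemma. The map $\iota g^{-1}\iota(z)=(Az-C)/(D-Bz)$ belongs to $\mathcal G$, and its generating function is obtained by exchanging $z$ and $w$. This proves the formula for the transpose. The product formula is the chain rule. The formula for $W_g^TK_w$ follows from $f^TW_g^TK_w=(W_gf)(w)$. Finally, summing the diagonal entries,
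$$\Tr W_g=\sum_{k\geq0}\frac1{2\pi i}\oint_{|z|=1}(Cz+D)^{-2s}\frac{g(z)^k}{z^{k+1}}\,dz=\frac1{2\pi i}\oint_{|z|=1}\frac{(Cz+D)^{-2s}}{z-g(z)}\,dz,$$
and the only pole in $\D$ is the real point $z_0$. $\square$

\medskip
For $1\leq b\leq p$ choose a real affine map $\phi_b$ of $\D$ onto $D_b$, and set $\phi_{\bar b}:=\gamma_b^{-1}\phi_b\iota$. Then for all $b\in\cA$, $\phi_b$ is a real M\"obius map of $\D$ onto $D_b$, and
\begin{equation}\label{charts}
\iota\phi_b^{-1}=\phi_{\bar b}^{-1}\gamma_b^{-1}.
\end{equation}
For $b\neq c$ the map $g_{bc}:=\iota\phi_b^{-1}\phi_c$ belongs to $\mathcal G$, because $D_b$ and $D_c$ have disjoint closures. It satisfies $\iota g_{bc}^{-1}\iota=g_{cb}$. We define
$$S_{bb}(s):=0,\qquad S_{bc}(s):=W_{g_{cb}}=W_{g_{bc}}^T\quad(b\neq c).$$
By Lemma \ref{comp}, this is a holomorphic family of admissible matrices for which claim $(1)$ holds.

\subsection{Trace formulas and the leading eigenvalue}
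Let $\gamma=\gamma_{c_1}\cdots\gamma_{c_k}$ be reduced. By \eqref{Agamma}, the only diagonal block of $A_\gamma$ that can be nonzero is
$$S_{\bar c_kc_1}S_{\bar c_1c_2}\cdots S_{\bar c_{k-1}c_k}.$$
It vanishes unless $\gamma\in\cC_k$. In that case it equals $W_g$ where, by \eqref{charts},
$$g=g_{c_k\bar c_{k-1}}\circ\cdots\circ g_{c_2\bar c_1}\circ g_{c_1\bar c_k}=\phi_{\bar c_k}^{-1}\gamma^{-1}\phi_{\bar c_k}.$$
The multiplier of $g$ at its attracting fixed point is $e^{-\ell(\gamma)}$. Therefore
$$\Tr\big((S(s)J_\rho)^k\big)=n\sum_{\gamma\in\cC_k}\chi(\gamma)\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}}.$$
We insert this in the identity $\det(1-zT)=\exp(-\sum_kz^k\Tr(T^k)/k)$, valid for trace class $T$ and small $z$. For $\re s>\delta$ the series has radius of convergence greater than $1$, by \eqref{pressure}, so we may take $z=1$. The conjugacy class of $\gamma\in\cC_k$ has $k/m(\gamma)$ representatives in $\cC_k$. We recover \eqref{zeta}, which proves claim $(2)$.

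If $W$ is trace class on $\cH$, then the map $B\mapsto WBW^*$ on Hilbert--Schmidt operators is unitarily equivalent to $W\otimes\overline W$. It is trace class, with trace $|\Tr W|^2$. Since $\cM_S(R)_b=\sum_cS_{bc}R_{\bar c}S_{bc}^*$, the operator $\cM_{S(s)}$ is trace class, and the computation above gives
$$\Tr_\cB\big(\cM_{S(s)}^k\big)=\sum_{\gamma\in\cC_k}\left|\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}}\right|^2=e^{kP(2\sigma)}\big(1+O(\theta^k)\big)$$
for some $\theta\in(0,1)$. The last equality uses \eqref{pressure} and $\ell(\gamma)\geq ck$. Hence $\det(1-z\cM_{S(s)})$ is the product of $1-ze^{P(2\sigma)}$ and a function that is holomorphic and without zeros for $|z|<\theta^{-1}e^{-P(2\sigma)}$. This proves claim $(3)$.

\subsection{The fixed vector and the Patterson--Sullivan measure}
Take $s=\delta/2$. For a real M\"obius map $\psi$ and $\xi\in\R$ with $\psi(\xi)\in(-1,1)$, write $K[\psi,\xi]=|\psi'(\xi)|^{\delta/2}K_{\psi(\xi)}$. Define real vectors of $\cH$ by
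$$x_b(\xi):=K[\phi_b^{-1},\xi]\quad(\xi\in\Lambda_b),\qquad y_b(\eta):=K[\iota\phi_b^{-1},\eta]\quad(\eta\in\Lambda\setminus\Lambda_b).$$
They depend continuously on $\xi$ and $\eta$, and they satisfy
\begin{align}
S_{bc}\,x_c(\eta)&=y_b(\eta)&&(b\neq c,\ \eta\in\Lambda_c),\label{id1}\\
x_b(\xi)^Ty_b(\eta)&=|\xi-\eta|^{-\delta}&&(\xi\in\Lambda_b,\ \eta\in\Lambda\setminus\Lambda_b),\label{id2}\\
y_{\bar b}(\eta)&=|\gamma_b'(\eta)|^{\delta/2}x_b(\gamma_b\eta)&&(\eta\in\Lambda\setminus\Lambda_{\bar b}).\label{id3}
\end{align}
Indeed, \eqref{id1} follows from $S_{bc}=W_{g_{bc}}^T$ and Lemma \ref{comp}, and \eqref{id3} follows from \eqref{charts}. With $\psi=\phi_b^{-1}$, the left side of \eqref{id2} equals
$$|\psi'(\xi)\psi'(\eta)|^{\delta/2}\,|\psi(\xi)-\psi(\eta)|^{-\delta},$$
understood as a limit if $\psi(\eta)=\infty$. This is $|\xi-\eta|^{-\delta}$ for every M\"obius map $\psi$.

We now set
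$$E_b:=\int_{\Lambda\setminus\Lambda_b}y_b(\eta)y_b(\eta)^T\,d\mu(\eta).$$
This defines a real symmetric element $E$ of $\cB$. The map $\gamma_b$ sends $\Lambda\setminus\Lambda_{\bar b}$ onto $\Lambda_b$. By \eqref{id3} and the transformation rule of $\mu$,
$$E_{\bar b}=\int_{\Lambda_b}x_b(\xi)x_b(\xi)^T\,d\mu(\xi).$$
Using \eqref{id1}, we get
$$\cM_{S_0}(E)_b=\sum_{c\neq b}S_{bc}E_{\bar c}S_{bc}^T=\sum_{c\neq b}\int_{\Lambda_c}y_by_b^T\,d\mu=E_b.$$
By \eqref{id2}, $\Tr(EE^\sharp)=\sum_b\Tr(E_bE_{\bar b})=I_2$. Finally, \eqref{id1} and \eqref{id2} give $x_a(\xi)^TS_{ab}\,x_b(\eta)=|\xi-\eta|^{-\delta}$ for $a\neq b$. Since $S_{aa}=0$,
$$\Tr\big((S_0E^\sharp)^3\big)=\sum_{a,b,c\ \mathrm{distinct}}\Tr\big(S_{ab}E_{\bar b}S_{bc}E_{\bar c}S_{ca}E_{\bar a}\big)=I_3.$$
This proves claim $(4)$ and completes the proof of Theorem \ref{box}. $\square$

\medskip
The following consistency check is not used in the proofs. The number $|P'(\delta)|I_2$ is the total mass of the Bowen--Margulis measure $|\xi-\eta|^{-2\delta}d\mu\,d\mu\,dt$. The number $I_3$ is the mass of the space of ordered triples of distinct limit points modulo $\Gamma$. Both masses make sense for a closed surface of area $A$, with $\delta=1$ and $\mu$ the Lebesgue measure, and they equal $\pi A$ and $2\pi A$. Formula \eqref{constant} then gives $A/3$. This agrees with the Plancherel count of zeros of the Selberg zeta function per sheet, which is $\frac A\pi\int_0^rt\tanh(\pi t)\,dt\sim Ar^3/3$.

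We end with two questions. Our argument uses that $S(s)$ is self-adjoint at $s=\delta/2$, and says nothing far from the real axis. Do the resonances of congruence or random covers accumulate at every point of the line $\re s=\delta/2$? Secondly, Moy \cite{Moy} has proved a low frequency gap for the Pollicott--Ruelle resonances of random covers of closed Anosov surfaces, given by half the pressure of $-2$ times the unstable Jacobian potential. Is this gap a barrier for all covers? The geodesic flow is still reversible, but the factorization \eqref{factor} relies on $\Gamma$ being free.

\end{document}
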